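\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Exact bounds for the level of real function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth real variety of dimension $d$ without real points. A theorem of Pfister says that $-1$ is a sum of $2^d$ squares in $\R(X)$, and the optimal bound has been known only for $d\leq 2$. We prove that the optimal bound for threefolds is $4$. Consequently, every nonnegative real polynomial in four variables is a sum of eight squares of rational functions. We also show that the optimal bound is $2^{j+1}$ whenever $2^j+j\leq d<2^{j+2}/3$. This determines it for a set of dimensions of lower density $1/3$.
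\end{abstract}

\maketitle

\section{Introduction}

A field $K$ is called \emph{nonreal} if $-1$ is a sum of squares in $K$. The least number of squares in such an expression is the \emph{level} $s(K)$, which is always a power of two. The \emph{Pythagoras number} $p(K)$ is the least $p$ such that every sum of squares in $K$ is a sum of $p$ squares. The function field of a smooth irreducible real variety $X$ is nonreal exactly when $X(\R)=\emptyset$. Levels of such fields control the number of squares needed in Hilbert's 17th problem.

Write $\Pf{a_1,\dots,a_r}=\langle 1,a_1\rangle\otimes\dots\otimes\langle 1,a_r\rangle$ for an $r$-fold Pfister form. The classical general bound is the following \cite{Pf67}, \cite[Chapter 6]{Pf95}.

\begin{theorem}[Pfister]\label{pfister}
Let $K$ be a function field of transcendence degree $d$ over $\R$. Every $d$-fold Pfister form over $K$ represents every nonzero sum of squares. In particular $p(K)\leq 2^d$, and $s(K)\leq 2^d$ if $K$ is nonreal.
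\end{theorem}

Let $s_d$ be the largest level of a nonreal function field of transcendence degree $d$ over $\R$. The conic without real points gives $s_1=2$, and the work of Cassels, Ellison and Pfister \cite{CEP} gives $s_2=4$; see also Colliot-Th\'el\`ene \cite{CT}. For $d\geq 3$ it has been an open question whether $s_d=2^d$ \cite[\S1.3]{BW}. The corresponding question for $p(\R(x_1,\dots,x_n))$, which lies between $n+2$ and $2^n$ for $n\geq 2$, was raised by Pfister \cite{Pf70}.

Earlier improvements of Theorem \ref{pfister} need geometric hypotheses. Benoist \cite{Be17} treated polynomials of low degree. Benoist and Wittenberg \cite{BW} proved that $s(\R(X))\leq 2^{d-1}$ if $X_\C$ is uniruled and $d$ is even or $d\leq 3$. Wu \cite{Wu} obtained the bounds $16$ and $64$ for certain fivefolds and sevenfolds, assuming rational connectedness of the variety or of the fibres of a fibration.

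We determine $s_d$ in the first open case and in infinitely many others. In the first part we prove (Theorem \ref{three}) that
\[ s_3=4. \]
Thus every real threefold without real points has a rational map to the quadric $x_0^2+\dots+x_4^2=0$. This removes the uniruledness hypothesis from the threefold case of \cite{BW}, and it gives $p(\R(x_1,\dots,x_4))\leq 8$ in place of $16$. In the second part we prove (Theorem \ref{exact}) that
\[ s_d=2^{j+1}\qquad\text{whenever}\qquad 2^j+j\leq d<2^{j+2}/3 .\]
For example, $s_{20}=s_{21}=32$ and $s_{37}=\dots=s_{42}=64$. In every other dimension we leave at most two possible values.

Both results use a fibration in curves over a rational base. We first solve a quadratic equation with coefficients that are analytic on the real locus of the base. A norm argument then gives an algebraic solution, at the price of one more Pfister factor. The use of Stein neighbourhoods for sums of squares is close to Benoist's work \cite{Be23}, and the topological input for threefolds is a Wu relation of the kind studied in \cite{BW}.

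Section \ref{sec:descent} contains the passage from analytic to algebraic solutions. Section \ref{sec:three} treats threefolds and Section \ref{sec:higher} treats higher dimensions. The last section lists the cases that remain open.

\section{Descent from analytic functions}\label{sec:descent}

\subsection{Notations}
Varieties are defined over $\R$, and $\sigma$ denotes complex conjugation. If $g$ is a function on a $\sigma$-stable set of complex points, we put $g^*(x)=\ov{g(\sigma x)}$. Our reference for quadratic forms is \cite{Lam}. An isotropic Pfister form is hyperbolic, so $s(K)<2^r$ holds exactly when the $r$-fold form $\Pf{1,\dots,1}$ is hyperbolic over $K$.

In this section $B$ is $\PP^n$ or $(\PP^1)^n$, with $n\geq0$. We put $N=B(\R)$ and $k=\R(B)$, and we fix an affine open subset $B_0\subset B$ containing $N$. The manifold $N$ is compact and connected. Let $M\supset k$ be the fraction field of the ring of real analytic functions on $N$. We call $a\in k$ \emph{positive} if it is regular and strictly positive at every point of $N$.

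\begin{definition}
A \emph{fibration} is a surjective morphism $\pi\colon X\to B$ with geometrically connected fibres, where $X$ is smooth and projective. We write $X_N\subset X(\C)$ for the preimage of $N$.
\end{definition}

For a fibration, $K=\R(X)$ is a regular extension of $k$. Hence $K\otimes_kM$ is a domain, and we denote its fraction field by $KM$.

\subsection{Meromorphic functions along the real fibres}

\begin{lemma}\label{analytic}
Let $\pi\colon X\to B$ be a fibration and $K=\R(X)$.
\begin{itemize}
\item[(a)] Every holomorphic vector bundle of positive rank defined near $X_N$ has a nonzero meromorphic section near $X_N$.
\item[(b)] The field of germs of meromorphic functions along $X_N$ is $KM(\sqrt{-1})$, and $KM$ is the subfield fixed by $g\mapsto g^*$.
\item[(c)] If the fibres over $N$ are curves, then $H^2(X_N,\cO)=0$, where $\cO$ is the restriction to $X_N$ of the sheaf of holomorphic functions on $X(\C)$.
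\end{itemize}
\end{lemma}

\begin{proof}
The set $N$ has a basis of connected $\sigma$-stable Stein neighbourhoods $U\subset B_0(\C)$. Fix a very ample line bundle $\cO(1)$ on $X$, and let $\mathcal F\neq0$ be a coherent analytic sheaf near $X_N$ whose support meets $X_N$. By the relative form of Serre's theorems \cite[Chapter IV]{BS} and Cartan's Theorem A, $\mathcal F(m)$ is generated by its sections on $\pi^{-1}(U)$ when $U$ is small and $m$ is large. This proves (a).

For (b), we first check that $K\otimes_kM$ embeds in the field of germs. Suppose that $\sum e_jf_j=0$, where the $e_j\in K$ are linearly independent over $k$ and $f_j\in M$. The $e_j$ remain linearly independent on a general fibre. So the $f_j$ vanish on a dense subset of $N$, and are zero.

Now let $g$ be a meromorphic germ. Applying the first paragraph to its ideal sheaf of denominators, we write $g$ as a quotient of two holomorphic sections of $\cO(m)$ on $\pi^{-1}(U)$. Proper direct images commute with analytification \cite[XII, 4.2]{SGA}. By Cartan's Theorem B, both sections are therefore $\cO(U)$-linear combinations of algebraic sections over $B_0$. Hence $g\in KM(\sqrt{-1})$.

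In (c), the fibres over a small $U$ are curves, so $R^2\pi_*\cO=0$ there. The other direct images are coherent and $U$ is Stein. Thus $H^2(\pi^{-1}(U),\cO)=0$, and we pass to the limit over $U$.
\end{proof}

\subsection{A norm of constant sign}

\begin{lemma}\label{approx}
Let $Y\to B$ be a finite morphism and let $\Sigma\subset Y(\C)$ be the preimage of $N$. Every continuous $g\colon\Sigma\to\C$ with $g^*=g$ is a uniform limit of regular functions on the real variety $Y\times_BB_0$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. For $b\in N$, the Chinese remainder theorem gives a regular function $g_b$ that agrees with $g$ on the finite fibre over $b$. By properness, $|g_b-g|<\varepsilon$ over a neighbourhood of $b$. Combine finitely many $g_b$ with a partition of unity on $N$. Then approximate the members of the partition by elements of $\R[B_0]$.
\end{proof}

The first step of the next proof is a version of the Artin--Mazur description of Nash functions \cite[\S8.4]{BCR}.

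\begin{lemma}\label{norm}
Let $L\subset M$ be a finite extension of $k$. There is $c\in L$ such that $-\Nm_{L/k}(c)$ is positive.
\end{lemma}

\begin{proof}
Let $Y\to B$ be the normalization of $B$ in $L$, and let $\Sigma\subset Y(\C)$ be the preimage of $N$. A regular function on $Y\times_BB_0$ is a meromorphic function on $N$ that is integral over the analytic functions, so it is analytic. Evaluation therefore defines a continuous section $\iota\colon N\to Y(\R)$.

For $b\in N$, Taylor expansion gives a retraction $\widehat\cO_{Y,\iota(b)}\to\widehat\cO_{B,b}$. The source is a domain because $Y$ is normal, and both rings have dimension $n$. So the retraction is an isomorphism, and $Y\to B$ is \'etale along $\iota(N)$. It follows that $\iota(N)$ is open and closed in $\Sigma$.

By Lemma \ref{approx} there is $c\in L$, regular on $\Sigma$, with $|c+1|<1$ on $\iota(N)$ and $|c-1|<1$ on the rest of $\Sigma$. Its norm is regular and has no zero on $N$. At a general point of $N$ this norm is a product of one negative number, some positive numbers and some pairs of complex conjugate numbers. So it is negative there, and hence on all of $N$.
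\end{proof}

We use the approximation theorem of Coste, Ruiz and Shiota \cite{CRS}: \emph{on a compact Nash manifold, every analytic solution $y=f(b)$ of a finite system of Nash equations $F(b,y)=0$ is a uniform limit of Nash solutions.} Recall that Nash functions on $N$ are analytic and algebraic over $k$.

\begin{proposition}\label{descent}
Let $\pi\colon X\to B$ be a fibration and let $\rho$ be a Pfister form over $K=\R(X)$. If $\rho$ is isotropic over $KM$, then $\rho\otimes\langle1,a\rangle$ is hyperbolic over $K$ for some positive $a\in k$.
\end{proposition}

\begin{proof}
After clearing denominators, $\rho$ has an isotropic vector $\sum e_j\otimes f_j$. Here the vectors $e_j$ over $K$ are linearly independent over $k$, and the $f_j$ are analytic functions on $N$, not all zero. Expand the equation $\rho(\sum e_j\otimes f_j)=0$ in a basis of $K$ over $k$ and clear denominators again. We obtain finitely many quadratic equations for the $f_j$, with coefficients in $\R[B_0]$. By \cite{CRS} they have a nonzero Nash solution, which generates a finite extension $L\subset M$ of $k$. Then $\rho$ is isotropic, hence hyperbolic, over the field $K\otimes_kL$.

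Choose $c$ as in Lemma \ref{norm} and put $a=-\Nm_{L/k}(c)$. Every nonzero scalar is a similarity factor of a hyperbolic form. Scharlau's norm principle \cite[Chapter VII, \S4]{Lam} now shows that $-a$ is a similarity factor of $\rho$ over $K$. Thus $\rho\otimes\langle1,a\rangle\cong\rho\perp-\rho$.
\end{proof}

\section{The level of real threefolds}\label{sec:three}

In this section $X$ is a smooth projective geometrically connected threefold with $X(\R)=\emptyset$. We take $B=\PP^2$ and $N=\PP^2(\R)$, and we put $q=b_0^2+b_1^2+b_2^2$.

\subsection{Strategy and characteristic classes}
We want to apply Proposition \ref{descent} to the form $\Pf{1,q/b_0^2}$. There are three steps.
\begin{enumerate}
\item We construct a cover $X'\to X$ of odd degree and a fibration $X'\to\PP^2$ for which the first homology of $X'_N/\sigma$ is under control.
\item We show that the topological obstruction to the analytic isotropy of the form vanishes.
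\item We descend, and remove the extra Pfister factor by Theorem \ref{pfister} for $\R(\PP^2)$.
\end{enumerate}

For a variety $Y$ without real points, put $\ov Y=Y(\C)/\sigma$. Let $\omega\in H^1(\ov Y,\Z/2)$ be the class of the double cover $Y(\C)\to\ov Y$, and let $\Z(1)$ be the corresponding local system. A vector bundle $F$ of rank $r$ on $Y$ descends to a real vector bundle $\ov F$ of rank $2r$ on $\ov Y$. We write $c_j(F)\in H^{2j}(\ov Y,\Z/2)$ for the reductions of Kahn's equivariant Chern classes \cite{Kahn}. They lift to classes with coefficients in $\Z(1)^{\otimes j}$, so $\Sq^1c_j(F)=j\,\omega\,c_j(F)$.

A line bundle $F$ has $w(\ov F)=1+\omega+c_1(F)$. By the splitting principle, for any $F$ and any real line bundle $\lambda$ with $w_1(\lambda)=u$,
\begin{equation}\label{sw}
w(\ov F)=\sum_j c_j(F)(1+\omega)^{r-j},\qquad
w_{2r}(\ov F\otimes\lambda)=\sum_j c_j(F)(u^2+u\omega)^{r-j}.
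\end{equation}

Put $c_j=c_j(T_X)$. The following identity is one of the Wu relations of Benoist and Wittenberg, who prove it also for fourfolds \cite{BW}. We include the short argument for threefolds.

\begin{lemma}\label{wu}
We have $\omega^5=\omega(c_1^2+c_2)$ in $H^5(\ov X,\Z/2)$.
\end{lemma}

\begin{proof}
By \eqref{sw}, the closed $6$-manifold $\ov X$ has $w_1=\omega$, $w_2=\omega^2+c_1$, $w_3=\omega^3$ and $w_4=c_1\omega^2+c_2$. Its fourth Wu class vanishes because $4>6/2$. This reads
\[0=w_4+w_3w_1+w_2^2+w_1^4=\omega^4+c_1\omega^2+c_1^2+c_2 .\]
Applying $\Sq^1$ gives $c_1\omega^3=0$. Multiplying the displayed identity by $\omega$ then gives the claim.
\end{proof}

\subsection{A family of curves with small first homology}
Fix an ample line bundle $H$ on $X$ and a large integer $l$. Put
\[E=T_X\otimes K_X\otimes H^{2l},\qquad Z=X\times\PP^1,\qquad \cE=E\boxtimes\cO(7),\qquad V=H^0(Z,\cE).\]
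The first Chern class of $K_X\otimes H^{2l}$ is $c_1$ modulo $2$, so
\begin{equation}\label{c2}
c_2(E)=c_1^2+c_2 .
\end{equation}
For large $l$ the rank three bundle $\cE$ is ample, and its sections generate the $1$-jets at any four distinct complex points. So the real vector space $V$ surjects onto the $1$-jets at any two distinct points of $\ov Z$.

Let $Y_v\subset Z$ be the zero locus of $v\in V$. A zero of $v$ is \emph{transverse} if the differential of $v$ is surjective there. The complex $3\times4$ matrices of rank at most two have real codimension $4$. Hence, among the sections vanishing at one or two given points of $\ov Z$, those with a non-transverse zero at one of these points have real codimension $4$.

We use Sommese's Lefschetz theorem \cite[Theorem 7.1.1]{Laz} in the following form: the zero locus of a section of an ample bundle of rank $r$ on a connected complex projective manifold of dimension greater than $r$ is nonempty and connected.

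\begin{lemma}\label{pi1}
If all zeros of $v$ are transverse, then $\pi_1(\ov{Y_v})\to\pi_1(\ov Z)$ is surjective.
\end{lemma}

\begin{proof}
It suffices to prove this for $Y_v(\C)\subset Z(\C)$. Fix $z_0\in Y_v(\C)$. Consider the complex sections that vanish at $z_0$ and have only transverse zeros. Their zero loci form a fibre bundle $\mathcal Y$ with connected fibres. This bundle has a section that is contracted to $z_0$ in $Z(\C)$, so $\pi_1(\mathcal Y)$ and $\pi_1(Y_v(\C))$ have the same image in $\pi_1(Z(\C))$. The complement of the section in $\mathcal Y$ is a dense Zariski open subset of a vector bundle over $Z(\C)\setminus\{z_0\}$. So this image is the whole group.
\end{proof}

Let $m$ be odd, and let $\varphi\colon\R^3\to V$ be a homogeneous polynomial map of degree $m$. It is a section of $\cE\boxtimes\cO(m)$ on $Z\times\PP^2$. Let $X'$ be its zero locus, and put
\[\wt W=\{(z,b)\in\ov Z\times S^2\mid \varphi(b)(z)=0\},\qquad W=\wt W/\{\pm1\}\subset\ov Z\times N,\]
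where $-1$ acts on $S^2$. We call $\varphi$ \emph{general} if the following hold:
\begin{itemize}
\item $X'$ is a smooth threefold;
\item $\wt W$ is cut out transversally, and so is a closed $4$-manifold;
\item there are only finitely many $(z,b)\in\wt W$ such that $z$ is a non-transverse zero of $\varphi(b)$.
\end{itemize}
General maps are dense among those of degree $m$. For the first two conditions this follows from the theorems of Bertini and Sard. The third concerns a locus of codimension $6+4$, which is the dimension of $\ov Z\times S^2$.

\begin{lemma}\label{general}
Let $\varphi$ be general. Then $X'\to X$ is generically finite of odd degree, and $X'\to\PP^2$ is a fibration whose fibres over $N$ are curves. We have $W=X'_N/\sigma$. The manifold $\wt W$ is connected, and $H_1(\wt W,\Z)$ is generated by the homology of any regular fibre of $\wt W\to S^2$.
\end{lemma}

\begin{proof}
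By the Lefschetz theorem, $X'$ and the fibres of $X'\to\PP^2$ are nonempty and geometrically connected. The degree of $X'\to X$ is the intersection number of three divisors of type $(7,m)$ on $\PP^1\times\PP^2$. This number is $21m^2$, which is odd. Each fibre over $N$ has dimension at least one at every point and has only finitely many non-transverse points, so it is a curve. The equality $W=X'_N/\sigma$ holds by definition.

Let $C\subset S^2$ be the finite set of critical values of $\wt W\to S^2$, and let $\wt W^\circ$ be the preimage of $S^2\setminus C$. It is a fibre bundle with connected fibres, and its complement has codimension two in $\wt W$. Hence $\wt W$ is connected and $H_1(\wt W^\circ,\Z)\to H_1(\wt W,\Z)$ is onto. The group $H_1(\wt W^\circ,\Z)$ is generated by the homology of a fibre and by one lift of a small loop around each point of $C$. We may take this lift inside a local section through a transverse point of the singular fibre. It then bounds a disc in $\wt W$.
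\end{proof}

We now use the freedom in the choice of $\varphi$ to kill the superfluous classes of the fibre.

\begin{proposition}\label{surgery}
There is a general $\varphi$, of some odd degree, such that $H_1(\wt W,\Z)\to H_1(\ov Z,\Z)$ is an isomorphism.
\end{proposition}

\begin{proof}
Choose $v_0\in V$ with only transverse zeros. Put $F=\ov{Y_{v_0}}$ and fix $z_0\in F$. By Lemma \ref{pi1}, the map $H_1(F,\Z)\to H_1(\ov Z,\Z)$ is onto, and its kernel is generated by loops $\gamma_1,\dots,\gamma_r$ that are contractible in $\ov Z$. We may assume that these loops, and the discs they bound, avoid $z_0$.

Let $D\subset S^2$ be a closed disc disjoint from $-D$, and let $D_1,\dots,D_r$ be disjoint closed discs in its interior. Choose continuous maps $g_i\colon D_i\to\ov Z\setminus\{z_0\}$ that restrict to $\gamma_i$ on $\partial D_i$. For $b\in D_i$, consider the sections in $V$ with transverse zeros at both $z_0$ and $g_i(b)$. They form a fibre bundle over $D_i$. Its fibre is the complement of a subset of codimension $4$ in a vector space, and so is simply connected. The constant section $v_0$ over $\partial D_i$ therefore extends over $D_i$.

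We obtain a continuous map $\varphi_0\colon D\to V$ with the following properties:
\begin{itemize}
\item it equals $v_0$ on $D^\circ=D\setminus\bigcup_i\operatorname{int}D_i$;
\item for $b\in D_i$, the section $\varphi_0(b)$ has transverse zeros at $z_0$ and $g_i(b)$.
\end{itemize}
Extend $\varphi_0$ to a continuous odd map $S^2\to V$ and approximate it uniformly by an odd polynomial map. Make this map homogeneous by multiplying its terms by powers of $q$. Finally, perturb it to a general $\varphi$.

Suppose that $\varphi$ is close enough to $\varphi_0$. Then a tubular retraction onto $F$ identifies the part of $\wt W$ over $D^\circ$ with $F\times D^\circ$. By the implicit function theorem, the transverse zeros $z_0$ and $g_i(b)$ persist, and they give two continuous sections of $\wt W$ over $D_i$. In $H_1(F\times D^\circ,\Z)$ the boundaries of these two discs are $[\partial D_i]$ and $[\gamma_i]+[\partial D_i]$. Hence $[\gamma_i]=0$ in $H_1(\wt W,\Z)$.

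By Lemma \ref{general}, $H_1(F,\Z)\to H_1(\wt W,\Z)$ is onto. Its kernel contains the kernel of the surjection $H_1(F,\Z)\to H_1(\ov Z,\Z)$, and the claim follows.
\end{proof}

\subsection{The obstruction class}
Fix $\varphi$ as in Proposition \ref{surgery}. Let $\lambda$ be the nontrivial line bundle on $N$, and put $u=w_1(\lambda)$, so that $u^3=0$. Let
\[\beta\colon H^2(W,\Z/2)\to H^3(W,\Z(1))\]
be the Bockstein homomorphism. Its reduction modulo $2$ is $\Sq^1+\,\omega$.

\begin{proposition}\label{obstruction}
We have $\beta(\omega(\omega+u))=0$.
\end{proposition}

\begin{proof}
The manifold $W$ is the transverse zero locus of a section of $\ov\cE\otimes\lambda$ on $\ov Z\times N$. By \eqref{sw}, $w_1(W)=4\omega+u+3\omega=\omega+u$. Poincar\'e duality therefore gives
\[H^3(W,\Z(1))\cong H_1(W,\Z^u),\]
where $\Z^u$ is the local system attached to the double cover $\wt W\to W$.

We claim that the natural map $H_1(W,\Z^u)\to H_1(\ov Z,\Z/2)$ is injective. The double cover gives an exact sequence
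\[H_1(W,\Z)\to H_1(\wt W,\Z)\to H_1(W,\Z^u)\to H_0(W,\Z)\to H_0(\wt W,\Z),\]
in which the first and last arrows are transfers. The last arrow is injective. By Proposition \ref{surgery} the deck transformation acts trivially on $H_1(\wt W,\Z)$, so the image of the first arrow contains $2H_1(\wt W,\Z)$. Thus $H_1(W,\Z^u)$ is a quotient of $H_1(\wt W,\Z)/2$. The composite map from $H_1(\wt W,\Z)/2$ to $H_1(\ov Z,\Z/2)$ is an isomorphism, which proves the claim.

The reduction of $\beta(\omega(\omega+u))$ modulo $2$ is $\omega^3+\omega u^2$. Since $\ov Z\to\ov X$ is a bundle of $2$-spheres, the two spaces have the same $H^1$. By the claim, it suffices to prove that
\[\int_W x\,(\omega^3+\omega u^2)=0\qquad\text{for all }x\in H^1(\ov X,\Z/2).\]

Put $h=c_1(\cO_{\PP^1}(1))$ and $t=u^2+u\omega$. Then $h^2=0$ and $t^2=u^2\omega^2$. By \eqref{sw}, the class of $W$ in $\ov Z\times N$ is
\[(h+t)^3+c_1(E)(h+t)^2+c_2(E)(h+t)+c_3(E).\]
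Its push-forward to $\ov X\times N$ is the coefficient of $h$. By \eqref{c2}, this coefficient is $u^2\omega^2+c_1^2+c_2$. Hence
\[\int_W x(\omega^3+\omega u^2)
=\int_{\ov X\times N}x(\omega^3+\omega u^2)(u^2\omega^2+c_1^2+c_2)
=\int_{\ov X}x\big(\omega^5+\omega(c_1^2+c_2)\big),\]
and this vanishes by Lemma \ref{wu}.
\end{proof}

\subsection{Four squares suffice}

\begin{theorem}\label{three}
In every nonreal function field of transcendence degree three over $\R$, the element $-1$ is a sum of four squares. Hence $s_3=4$.
\end{theorem}

\begin{proof}
We may assume that the field does not contain $\sqrt{-1}$. It is then $\R(X)$ for some $X$ as above. Let $X'$ and $W$ be as in Proposition \ref{obstruction}. Put $K=\R(X')$ and $q_0=q/b_0^2$.

Let $\cO_W$ be the sheaf on $W=X'_N/\sigma$ of germs of holomorphic functions $g$ with $g^*=g$. Taking invariants in Lemma \ref{analytic}(c) gives $H^2(W,\cO_W)=0$. The exponential sequence
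\[0\to\Z(1)\to\cO_W\to\cO_W^\times\to0\]
then shows that $H^2(W,\cO_W^\times)$ injects into $H^3(W,\Z(1))$. The composite
\[H^2(W,\{\pm1\})\to H^2(W,\cO_W^\times)\to H^3(W,\Z(1))\]
is $\beta$. By Proposition \ref{obstruction}, the class $\omega(\omega+u)$ therefore maps to zero in $H^2(W,\cO_W^\times)$.

The square roots of $-1$, and the square roots of $-q$ in $\cO_{\PP^2}(1)$, form double covers of $W$ with classes $\omega$ and $\omega+u$. Let $\mathcal A$ be the associated quaternion algebra over $\cO_W$. It is locally generated by $I$ and $J$ with $IJ=-JI$, $I^2=-1$ and $J^2=-q$, where $q$ is read in a local frame of $\cO_{\PP^2}(1)$. The Brauer class of $\mathcal A$ is the image of the cup product $\omega(\omega+u)$, which is zero. Hence $\mathcal A\cong\mathcal F\otimes\mathcal F^\vee$ for a locally free $\cO_W$-module $\mathcal F$ of rank two.

The module $\mathcal F$ is the germ of a $\sigma$-equivariant holomorphic vector bundle along $X'_N$. By Lemma \ref{analytic}(a), both $\mathcal F$ and $\mathcal F^\vee$ have nonzero meromorphic sections. Taking real or imaginary parts makes these sections invariant. Their tensor product is a nonzero meromorphic section of $\mathcal A$ of reduced norm zero. By Lemma \ref{analytic}(b), the norm form $\Pf{1,q_0}$ is isotropic over $KM$.

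Proposition \ref{descent} now gives a positive $a\in k=\R(\PP^2)$ such that $\Pf{1,q_0,a}$ is hyperbolic over $K$. Both $a$ and $q_0$ are sums of squares in $k$. By Theorem \ref{pfister}, the form $\Pf{1,q_0}$ represents $a$ and the form $\Pf{1,1}$ represents $q_0$. So over $k$ we have
\[\Pf{1,q_0,a}\cong\Pf{1,q_0,1}\cong\Pf{1,1,1}.\]
Thus $\Pf{1,1,1}$ is isotropic over $K$. The degree $[K:\R(X)]$ is odd, so Springer's theorem shows that it is isotropic over $\R(X)$. Therefore $s(\R(X))\leq4$.

Adjoining a variable does not change the level, so $s_3\geq s_2=4$.
\end{proof}

\begin{corollary}\label{four}
Every nonnegative polynomial in $\R[x_1,\dots,x_4]$ is a sum of eight squares in $\R(x_1,\dots,x_4)$.
\end{corollary}

\begin{proof}
For a real field $F$, one has $p(F(t))\leq2^{r+1}$ if and only if every finite nonreal extension of $F$ has level at most $2^r$ \cite[Chapter XI]{Lam}. Apply this to $F=\R(x_1,x_2,x_3)$.
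\end{proof}

\section{The level in higher dimensions}\label{sec:higher}

We now use products of projective lines as bases. Write $T^n=(\PP^1)^n(\R)$.

\subsection{Functions with positive real part}
The analytic step in the next proof is a Wiener--Hopf factorization along the real circle.

\begin{proposition}\label{torus}
Let $n\geq1$, and let $f\colon X\to(\PP^1)^n$ be a finite morphism whose first $n-1$ components define a fibration $\pi\colon X\to(\PP^1)^{n-1}$. Suppose that $e\in\R(X)$ is regular and has positive real part on $f^{-1}(T^n)\subset X(\C)$. Then $e$ is a sum of $2n$ squares in $\R(X)$.
\end{proposition}

\begin{proof}
Put $B=(\PP^1)^{n-1}$ and $K=\R(X)$, and let $t$ be the last component of $f$. Let $\Delta_+\subset\PP^1(\C)$ be a small open neighbourhood of the closed upper hemisphere, and put $\Delta_-=\sigma\Delta_+$. Let $U$ be a small connected $\sigma$-stable neighbourhood of $N=T^{n-1}$, and put
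\[\Omega_\pm=\pi^{-1}(U)\cap t^{-1}(\Delta_\pm).\]
By compactness, we may assume that $e$ is holomorphic with positive real part on $\Omega_+\cap\Omega_-$. Its principal square root there satisfies $(\sqrt e)^*=\sqrt e$.

Glue the trivial line bundles on $\Omega_+$ and $\Omega_-$ by $\sqrt e$. After shrinking $U$, Lemma \ref{analytic}(a) gives generically nonzero meromorphic functions $m_\pm$ on $\Omega_\pm$ with $m_+=\sqrt e\,m_-$ on the overlap. The formulas
\[g=m_+^2=e\,m_-^2,\qquad w=m_+m_-^*=m_-m_+^*\]
define meromorphic functions on all of $\pi^{-1}(U)$. They satisfy $w^*=w$ and $gg^*=e\,w^2$. By Lemma \ref{analytic}(b), the element $e=(g/w)(g/w)^*$ is a sum of two squares in $KM$.

If $n=1$, then $M=\R$ and we are done. Let $n\geq2$. Applying Proposition \ref{descent} to $\Pf{1,-e}$ gives a positive $a\in\R(B)$ with $\Pf{1,a}\cong e\Pf{1,a}$ over $K$. Hence
\[e=y_1^2+y_2^2+a\,(y_3^2+y_4^2)\qquad\text{with }y_i\in K .\]
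By induction, applied to the identity map of $(\PP^1)^{n-1}$, the function $a$ is a sum of $2n-2$ squares. Grouping these in pairs and using the two-square identity, we see that $a(y_3^2+y_4^2)$ is also a sum of $2n-2$ squares.
\end{proof}

\begin{lemma}\label{model}
Let $X_0$ be a smooth projective geometrically connected variety of dimension $d\geq2$. There are a birational morphism $X\to X_0$ and a finite morphism $f\colon X\to(\PP^1)^d$ whose first $d-1$ components define a fibration.
\end{lemma}

\begin{proof}
Let $H$ be very ample. Choose general real sections $\xi_1,\eta_1,\dots,\xi_d,\eta_d$ of $H^d$. Let $X\subset X_0\times(\PP^1)^d$ be defined by the equations $\alpha_j\xi_j=\alpha_j'\eta_j$, where $[\alpha_j:\alpha_j']$ is the $j$-th coordinate. By Bertini's theorem, $X$ is smooth. The map $X\to X_0$ has connected fibres and is an isomorphism over a dense open set, so it is birational. An intersection of $d-1$ ample divisors on $X_0$ is geometrically connected. Hence so are the fibres of $X\to(\PP^1)^{d-1}$.

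Vanishing on a given irreducible subvariety of positive dimension imposes at least $d+1$ conditions on sections of $H^d$. So the $d$-tuples of sections with infinitely many common complex zeros form a locus of codimension at least $d+1$. Our general family of $d$-tuples has dimension $d$, and therefore avoids this locus. Thus $f$ is finite.
\end{proof}

The next proof starts from an odd map to a sphere. The link between such maps and levels goes back to Dai, Lam and Peng \cite{DLP}.

\begin{proposition}\label{upper}
For all $d\geq1$ we have $s_d\leq3d$.
\end{proposition}

\begin{proof}
We may assume that $d\geq2$ and that the field does not contain $\sqrt{-1}$. It is then $\R(X)$, with $X(\R)=\emptyset$ and $f$ as in Lemma \ref{model}. The set $\Sigma=f^{-1}(T^d)$ is a compact semialgebraic set of dimension at most $d$ on which $\sigma$ acts freely. Since $S^d$ is $(d-1)$-connected, there is a continuous map $\psi=(\psi_0,\dots,\psi_d)\colon\Sigma\to S^d$ with $\psi\circ\sigma=-\psi$.

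The functions $\sqrt{-1}\,\psi_j$ are fixed by $*$, and their squares add up to $-1$. By Lemma \ref{approx}, we can approximate them by $h_j\in\R(X)$ so closely that $e=-\sum_jh_j^2$ has positive real part on $\Sigma$. By Proposition \ref{torus}, $e$ is a sum of $2d$ squares. So $\sum_jh_j^2+e=0$ is a nontrivial relation between $3d+1$ squares.
\end{proof}

\subsection{Exact values}
The matching lower bound comes from Pfister neighbours over a base of small dimension.

\begin{proposition}\label{lower}
If $j\geq1$ and $d\geq2^j+j$, then $s_d\geq2^{j+1}$.
\end{proposition}

\begin{proof}
It suffices to treat $d=2^j+j$. Put $F=\R(t_0,\dots,t_j)$ and $\rho=\Pf{1+t_0^2,\dots,1+t_j^2}$. Let $\rho'$ be a subform of $\rho$ of dimension $2^j+1$, and let $K=F(\rho')$ be the function field of its quadric. It has transcendence degree $(j+1)+(2^j-1)=d$. It is nonreal, because $\rho'$ is positive definite at every ordering of $F$ and is isotropic over $K$.

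Suppose that $s(K)\leq2^j$. Then the $(j+1)$-fold form $\tau=\Pf{1,\dots,1}$ is hyperbolic over $K$. The form $\rho'$ is isotropic over $F(\rho)$, so the extension $F(\rho)(\rho')/F(\rho)$ is purely transcendental. Hence $\tau$ is hyperbolic over $F(\rho)$. Since $\tau$ is anisotropic over $F$, the Cassels--Pfister subform theorem \cite[Chapter X, \S4]{Lam} gives $\rho\cong\tau$.

But $\tau$ is hyperbolic over $\C(t_0,\dots,t_j)$, whereas $\rho$ is anisotropic there. Indeed, the $1+t_i^2$ are local parameters at the point $(\sqrt{-1},\dots,\sqrt{-1})$, and $\rho$ is anisotropic over the iterated Laurent series field in these parameters. This is a contradiction.
\end{proof}

\begin{theorem}\label{exact}
Let $j\geq1$.
\begin{itemize}
\item[(a)] If $2^j+j\leq d<2^{j+2}/3$, then $s_d=2^{j+1}$.
\item[(b)] If $2^j+j\leq d\leq 2^{j+1}+j$, then $s_d\in\{2^{j+1},2^{j+2}\}$.
\end{itemize}
\end{theorem}

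\begin{proof}
In both cases $s_d\geq2^{j+1}$ by Proposition \ref{lower}. In (a) we have $3d<2^{j+2}$. In (b) we have $3d<2^{j+3}$, because $3j<2^{j+1}$. Since $s_d$ is a power of two, Proposition \ref{upper} gives the result.
\end{proof}

The intervals in (b) cover all $d\geq3$. The $j$-th interval in (a) contains $2^j/3-O(j)$ integers, so these intervals together have lower density $1/3$.

\section{Conclusion and open questions}

We now know $s_d$ for $d\leq3$ and in the ranges of Theorem \ref{exact}(a). The first undecided case is $d=4$, where $s_4$ is $4$ or $8$. Proposition \ref{upper} also gives $s_5\leq8$ and $s_{10}\leq16$. All the exact values that we know agree with the formula $s_d=2^{\lfloor\log_2d\rfloor+1}$, and it is natural to ask whether this formula always holds.

A main case is $d=2^r-1$. Does every real variety of this dimension without real points have a rational map to the anisotropic quadric of the same dimension? The answer is yes for $r=1$, and for $r=2$ by Theorem \ref{three}. Our proof does not extend to $r=3$, for two reasons. The obstruction class is no longer dual to a class in $H_1$, and the last step used that the base is a surface.

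We have not determined any new Pythagoras number of a rational function field. Corollary \ref{four} and the classical lower bound give $6\leq p(\R(x_1,\dots,x_4))\leq8$.

Finally, Lemma \ref{approx} uses Weierstrass approximation, so our upper bounds are proved over $\R$ only. Theorem \ref{pfister} holds over every real closed field, and we do not know whether the same is true of Theorem \ref{three}.

\end{document}
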